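\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Rhombus tilings of an octagon]{The arctic phenomenon for rhombus tilings of an octagon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every rhombus tiling of a large octagon with side lengths
$a,b,c,d,a,b,c,d$, in arbitrary proportions, is frozen to a macroscopic depth along the whole
boundary, except near two points on each side.
\end{abstract}

\maketitle
\noindent{\small {\it Mathematics Subject Classification}: 52C20; 05A16, 05B45, 60C05, 82B20}

\section{Introduction}

Consider a centrally symmetric convex octagon with integer side lengths $a,b,c,d,a,b,c,d$, and put
$N=a+b+c+d$. Its four edge directions, which we keep fixed, span six types of rhombi with sides of
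length $1$. If all angles of the octagon are equal, these are the squares and $45^\circ$ rhombi
used to model octagonal quasicrystals. We ask what a tiling by these rhombi looks like when it is
chosen uniformly at random.

For a hexagon the answer is known in great detail. Cohn, Larsen and Propp \cite{CLP} found the limit
shape, which is frozen outside the inscribed ellipse. This is the \emph{arctic phenomenon}, first
proved for the Aztec diamond in \cite{JPS}. Their conjecture on the probability of a fixed rhombus was
confirmed at the centre by Fischer \cite{F}, and in general in \cite{BKMM,G}. For other regions tiled
with three edge directions we now know limit shapes \cite{CKP,KO}, local statistics \cite{Ag} and,
for polygons, height fluctuations \cite{H}.

This theory rests on determinants and on the monotonicity of a scalar height function. Both are
lost when a fourth direction is added. Elnitsky \cite{E} enumerated the tilings of octagons in which two
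of $a,b,c,d$ equal $1$. The general formula of Destainville, Mosseri and Bailly \cite{DMB2} is a sum over
pairs of plane partitions, and even its exponential growth rate is known only numerically \cite{HW}.
The effect of the boundary has been studied by simulations and by a heuristic variational principle
\cite{DMB1,DWMB}. We know of no published proof that a typical tiling of an octagon has macroscopic
frozen regions. We show that such regions line the entire boundary.

Call a rhombus of a tiling \emph{frozen} if it lies in a parallelogram which has one side on the
boundary of the octagon and is tiled by translates of this rhombus.

\begin{theo}\label{th1}
For every $\delta>0$ there is an $\varepsilon>0$ with the following property. If $N$ is large and
$a,b,c,d\ge\delta N$, then for all but a fraction $e^{-\sqrt N}$ of the rhombus tilings of the octagon
one can choose two points on each side so that every rhombus at distance at most $\varepsilon N$ from
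the boundary, and at least $\delta N$ from these sixteen points, is frozen.
\end{theo}

In particular, a positive proportion of the area is frozen. The sixteen points take the place of the six
points at which the arctic ellipse touches the hexagon.

Theorem~\ref{th1} follows from a statement about a single side, say one of length $d$. Going
round the octagon from this side, label the directions of the next three sides $1,2,3$, and let
their lengths be $a,b,c$. At each unit edge of our side there starts a \emph{ribbon}, that is, a
chain of rhombi glued along translates of this edge. Recording the other edge direction of each
rhombus turns the ribbon into a word in the letters $1,2,3$. Denote these words by $W_0,\dots,W_{d-1}$,
beginning next to the side of direction $1$.

\begin{theo}\label{th2}
For every $\delta>0$ there is an $\varepsilon>0$ such that, if $N$ is large and $a,b,c,d\ge\delta N$,
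the following holds with probability at least $1-\exp(-N^{2/3})$. Whenever $s'\ge s+\delta N$, each
of the first $\lfloor\varepsilon N\rfloor$ letters of $W_s$ is less than or equal to each of the first
$\lfloor\varepsilon N\rfloor$ letters of $W_{s'}$.
\end{theo}

We do not determine the arctic curve. The sixteen points may depend on the tiling, and we do not
exclude that some of them coincide or lie at corners. Polygons with ten or more sides are not covered.

The proof uses no formula for the number of tilings of the octagon. It shows that unwanted
tilings are rare by modifying them in many ways. In Section~\ref{words} we translate a tiling into a
process which sorts a word. In Section~\ref{crowd} we show that the first letter to approach the left end of
the word is followed by a crowd. From this we deduce in Section~\ref{dominance} that if the conclusion of
Theorem~\ref{th2} fails, then for a long time almost all letters near the left end are $2$'s. This
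last situation is excluded in Section~\ref{reroute} by rerouting two or three letters.
Section~\ref{proofs} contains the proofs of the theorems.

\section{From rhombus tilings to histories of words}\label{words}

A \emph{swap} replaces two adjacent letters $ij$, $i<j$, by $ji$; we say that $j$ \emph{overtakes} $i$.
A \emph{history} is a sequence of swaps and of \emph{ticks} of a clock, applied to an initial word.
Sequences are identified if they differ by commuting consecutive swaps at disjoint places. The
\emph{time} of a swap is the number of ticks before it. Equal letters keep their order, so we may
speak of the $x$th $1$, the $p$th $2$, and so on, always counting from the left.

Contracting the $d$ ribbons leaves a tiling of a hexagon with $d$ weakly ordered monotone paths on
it. Hence tilings of the octagon correspond bijectively to the histories with $d$ ticks which lead
from $1^a2^b3^c$ to $3^c2^b1^a$, see \cite{E,DMB1}. The word obtained after all swaps of time at
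most $t$ is $W_t$. Probabilities refer to the uniform measure on these histories. This measure is preserved
by \emph{reversal}, which runs time backwards and replaces each letter $i$ by $4-i$.

We need two ways to encode a history with a given initial word. The \emph{record} of a letter lists,
in order, the ticks and the values of the letters with which it is swapped. Regard letters and ticks as
pseudolines. An arrangement of pseudolines is determined once we know, for any three lines which cross pairwise, the order in
which one of them meets the other two, see \cite{FW}. Three such lines are of three different
kinds. This gives the first encoding.

\smallskip
\noindent(E1) \emph{A history is determined by the records of its $1$'s and $2$'s. It is also determined by the
history obtained by deleting one letter, together with the value, initial place and record of this letter.}
\smallskip

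Call the letters $2$ and $3$ \emph{large}, and say that the $r$th large letter of the current word is
on \emph{track} $r$. The \emph{passage} $(r,x)$ is the swap in which the letter on track $r$ overtakes
the $x$th $1$. An \emph{exchange} is a swap of a $2$ and a $3$. It lies in \emph{gap} $r$ if it
concerns the tracks $r$ and $r+1$, and its \emph{column} is the number of $1$'s to its left. Each
exchange in gap $r$ increases the number of $3$'s on the first $r$ tracks. So gap $r$ contains at
most $r$ exchanges, and the $i$th of them always concerns the same two letters. The columns of the
exchanges therefore tell us which letter makes each passage, and (E1) gives the second encoding.

\smallskip
\noindent(E2) \emph{A history is determined by the times of the passages and the times and columns
of the exchanges in each gap.}
\smallskip

The \emph{date} of an exchange is its time plus the number of $1$'s to its right. It lies in $[0,N]$.
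If the times of the passages are known, then the gap and the date of an exchange determine its time
and column.

Now suppose that only two different letters occur. The histories between two given words of length at
most $h$, with $T$ possible times, are then the fillings of a skew shape $\nu$ with $T$ values which
increase weakly along rows and columns. The shape has fewer than $h$ antidiagonals. Let $R_\nu(T)$ be the number
of these fillings, and let $\vol(\nu)$ be the volume of the polytope of such fillings with real values in $[0,1]$.

\begin{lem}\label{count}
We have
\begin{equation}\label{vol}
\vol(\nu)\,T^{|\nu|}\le R_\nu(T)\le\vol(\nu)\,(T+h)^{|\nu|},\qquad
R_\nu(T)\ge\lfloor T/h\rfloor^{|\nu|}.
\end{equation}
If $\nu$ is a partition with row lengths $w\ge\ell_1\ge\dots\ge\ell_M\ge0$, and $T\ge M$, then
\begin{equation}\label{hook}
R_\nu(T)\ge\binom{w+M}{M}^{-M}\prod_{r=1}^M\binom{T-M+\ell_r}{\ell_r}.
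\end{equation}
\end{lem}

\noindent{\bf Proof.} Rounding down the points of the dilated polytope gives the first
inequality. Adding $i$ to the entries of the $i$th antidiagonal makes a filling strictly increasing. The
unit cubes at the resulting points lie in the polytope dilated by $T+h$, which gives the second. For
the third, reserve $\lfloor T/h\rfloor$ consecutive values for each antidiagonal. Finally, by the
hook-content formula \cite[Section~7.21]{St}, the number of column-strict fillings is
$\prod_{(r,j)\in\nu}(T+j-r)/\mathrm{hook}(r,j)$. Here $T+j-r\ge T-M+j$ and
$\mathrm{hook}(r,j)\le\ell_r-j+1+M$, and \eqref{hook} follows.\qed

\medskip
All our probability estimates come from double counting. Suppose that each history in a set
$\mathcal B$ can be modified in at least $X$ ways, and that no history results from more than $Y$ of all these
modifications. Then $\mathcal B$ has probability at most $Y/X$. From now on $N$ is assumed to be large.

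\section{From a first arrival to a crowd}\label{crowd}

\begin{lem}\label{arrival}
There is an absolute constant $0<\gamma<1$ such that the following holds with probability at least
$1-\exp(-N^{3/4})$, simultaneously for all integers $P$, $g\ge1$ and $t_0\ge0$ with $N/\log N\le P\le a$ and
$t_0+gP\le d$. Suppose that the $P$th $1$ is not overtaken before time $t_0$, and is overtaken at most
$\gamma P$ times before time $t_0+gP$. Then every passage $(r,x)$ with $x\le P$ has a time $t$ with
\[
x+\frac{t-t_0}{g}>\frac{3P}{4}.
\]
\end{lem}

\noindent{\bf Outline of the proof of Lemma~\ref{arrival}.} We call $x+(t-t_0)/g$ the \emph{level} of the
passage. The passages of level at most $y$ lie in a triangle of the $(t,x)$-plane. If only a few tracks
enter this triangle, then we can reroute them along its hypotenuse, and each track which went far into the
triangle gains entropy. The interactions between the tracks contribute a smaller term. Hence at most half as many
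tracks enter a slightly smaller triangle, and we iterate.

\medskip
\noindent{\bf Proof of Lemma~\ref{arrival} -- The details.} Fix $P,g,t_0$, and consider only histories in which the $P$th
$1$ is not overtaken before $t_0$. Let $M(y)$ be the number of tracks which have a passage with $x\le P$ and level at
most $y$. These are the first $M(y)$ tracks. For an integer $1\le M\le\gamma P$ put
\[
S=\lceil (P/M)^{1/3}\rceil,\qquad \zeta=S^{-1/5}.
\]
We claim that, for $3P/4\le y\le P$ and small $\gamma$,
\begin{equation}\label{half}
\operatorname{Prob}\big(M(y)\le M,\ M(y-\zeta P)>M/2\big)\le\exp(-\zeta^2MP/100).
\end{equation}
This suffices. Indeed, the hypothesis of the lemma gives $M(P)\le\lfloor\gamma P\rfloor$. Starting there, we
replace $(M,y)$ by $(\lfloor M/2\rfloor,y-\zeta P)$ until $M=0$. The sum of the numbers $\zeta$ used is at
most $\sum_{j\ge0}(\gamma2^{-j})^{1/15}\le1/4$. Since $S\le2P^{1/3}$, the bound \eqref{half} is at most
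$\exp(-N^{4/5})$, and there are only $N^{O(1)}$ events to consider.

To prove \eqref{half} set $v=\lfloor P/S^2\rfloor$, $w=Sv$ and $h=gw$. By taking $\gamma$ small we make $S$ as
large as we wish, and we have
\begin{equation}\label{sizes}
M\le v,\qquad \frac P{2S}\le w\le\frac PS,\qquad \frac P{S^3}\le M\le\frac{8P}{S^3},\qquad S^2\log N=O(P).
\end{equation}

\medskip
\noindent{\bf Step 1: Choice of a staircase.} \emph{Block} $i$ consists of the $1$'s with numbers
$iw+1,\dots,(i+1)w$. A passage belongs to the block of its $1$. An exchange in column $x$ belongs to the
block of the $(x+1)$st $1$. The passages $(r,iw+1)$ are the \emph{exits} of block $i$.

There are at least $\zeta S/4$ integers $k$ with $y-\zeta P/2\le kw\le y-2w$. For such a $k$ put
\[
H_i=t_0+(k-i)h,\qquad 0\le i\le k.
\]
A swap of block $i$ is \emph{early} if its time is less than $H_i$, and \emph{critical} if its time
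lies in $[H_i,H_i+h)$. Block $k$ has no early swaps. Early and critical passages have level less than
$(k+2)w\le y$. An exchange is preceded by passages of both its tracks in the same block. So all early and
critical swaps concern only the first $M$ tracks. Among the first $P$ letters $1$ these tracks have at most $MP$
passages and $2SM$ exits, and they have at most $M^2$ exchanges with each other. A swap is critical for at
most one $k$. Hence we can choose $k$ such that there are
\begin{equation}\label{few}
O\big(MP/(\zeta S)\big)\ \text{critical swaps}\qquad\text{and}\qquad O(M/\zeta)\ \text{critical exits}.
\end{equation}

For each block and each track or gap, the early swaps form an interval in the list of all passages of the
track or all exchanges of the gap. So do the critical swaps. We fix $k$ and all these intervals. By
\eqref{sizes} there are $N^{O(MS)}=e^{O(MP/S)}$ possibilities.

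Let $\ell_{i,r}$ be the number of early passages of track $r$ in block $i$, and let $\ell$ be the sum of
these numbers. Let $F$ be the number of pairs $(i,r)$ with $\ell_{i,r}=w$, and let $\rho$ be the number of early
exchanges. We shall compare both $X$ and $Y$ with
\[
Q=\alpha^{\ell}\beta^{hF}g^{\rho},\qquad\text{where }\ \alpha=1+g,\quad\beta=1+1/g.
\]

\medskip
\noindent{\bf Step 2: The modification.} The swaps of a block depend on the rest of the history only
through the order in which large letters arrive at its right end, and the times by which they have
arrived. Letters may wait at either end of the block without obstructing it. The early swaps of block $i$
have two effects. They rearrange the first large letters to arrive, at most $M$ in number, and they move track $r$ past
$\ell_{i,r}$ letters $1$. For every $i<k$ we erase the early swaps and proceed as follows.
\begin{enumerate}
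\item At times in $[H_i,H_i+gv)$ we carry out the same rearrangement, in any way, while the letters
concerned wait at the right end of the block.
\item At times in $[H_i+gv,H_i+h-gv)$ we carry out the early passages, in any way.
\item We move each critical swap from its time $H_i+\tau$ to the time $H_i+h-gv+\lfloor\tau/S\rfloor$,
keeping the order of these swaps.
\end{enumerate}
All other swaps remain as they are. No swap of block $i$ now occurs before $H_i$. All early and critical
swaps of block $i+1$ are completed by then, since $H_{i+1}+h=H_i$. No swap has been moved to an earlier time.
So the letters arrive at each block in the old order and in time, and we obtain a history.

By \eqref{vol} and $v\ge M$, there are at least $g^\rho$ choices in (1) altogether. To (2) we apply \eqref{hook}
with $T=h-2gv$, so that $T-M\ge(1-3/S)h$. For $j\le w$ we have
\[
\binom{T-M+j}{j}\ge\Big(1-\frac3S\Big)^j\binom{h+j}{j},\qquad
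\binom{h+j}{j}\ge\alpha^j,\qquad
\binom{h+w}{w}\ge\frac{\alpha^w\beta^h}{h+w+1}.
\]
There are at most $2SM$ pairs $(i,r)$, and $\log\binom{w+M}{M}=O(M\log S)$. Using \eqref{sizes} we obtain
\begin{equation}\label{X}
X\ge Q\,e^{-O(MP/S)}.
\end{equation}

\medskip
\noindent{\bf Step 3: Recovering the old history.} By (E2) we need the old times of the critical swaps, the old
times and columns of the early exchanges, and the old times of the early passages.

Each critical swap has at most $S$ possible old times. If a gap has $j\le M$ early exchanges, then their
times and their columns are monotone, which leaves at most
\[
\binom{gP+j}{j}\binom{P+j}{j}\le g^j\binom{P+M}{M}^2
\]
possibilities. So the early exchanges contribute at most $g^\rho e^{O(M^2\log S)}$.

We split the early passages of track $r$ into \emph{runs}, that is, maximal sequences $(r,x),(r,x-1),\dots$
Suppose that a run has $L$ passages and meets the $j$ blocks $i,i-1,\dots,i-j+1$. It starts at the right end of
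block $i$ and crosses all these blocks completely, except possibly the last. The preceding exit from block
$i+1$ is not early, but occurs before $H_i$, so it is critical. Consequently there are $O(M/\zeta)$ runs
in all, and the times of our run lie in $[H_{i+1},H_{i+1}+jh)$.

Consider a random walk which starts at $H_{i+1}$ and whose independent increments take the value $u\ge0$ with probability
$\alpha^{-1}\beta^{-u}$. Each possible sequence of times for the run has probability at least
$\alpha^{-L}\beta^{-jh}$ under this walk. So there are at most $\alpha^L\beta^{jh}$ such sequences. An incomplete last block
contributes a factor $\beta^h\le e^w$ which is not included in $Q$.

Now we use $M(y-\zeta P)>M/2$. Each of the first $\lfloor M/2\rfloor+1$ tracks has a passage $(r,x)$ of level at most
$kw-\zeta P/2$. Such a passage is early. If its run starts in block $i$, then it is the $L_0$th
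passage of the run, where $L_0=(i+1)w-x+1\le P$, and its time $t$ satisfies
\[
t-H_{i+1}\le g(L_0-\zeta P/2).
\]
Independent non-negative random variables $Z_i$ satisfy
\[
\operatorname{Prob}\Big(\sum Z_i\le\sum\mathbb EZ_i-z\Big)\le\exp\Big(-\frac{z^2}{2\sum\mathbb EZ_i^2}\Big),
\]
see \cite{M}. Our increments have mean $g$ and second moment at most $3g^2$. Summing over $x$, we gain a factor
$Pe^{-\zeta^2P/24}$ for each of these tracks. Together with \eqref{few} this gives
\[
Y\le Q\exp\Big(O\Big(\frac{MP\log S}{\zeta S}\Big)\Big)\big(Pe^{-\zeta^2P/24}\big)^{M/2}.
\]
We divide by \eqref{X} and sum over the data fixed in Step~1. Since $\zeta^3S=S^{2/5}$ is much larger than $\log S$,
this proves \eqref{half}.\qed

\section{From a crowd to the dominance of the middle letter}\label{dominance}

A crowd of large letters produces a burst of swaps. We first show that such a burst cannot be followed by a pause.
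Let $V_x(t)$ be the number of swaps before time $t$ which are passages of one of the first $x$ letters $1$, or
exchanges in a column less than $x$.

\begin{lem}\label{rate}
With probability at least $1-e^{-N}$ the following holds for all $x,t_0,T,U$ with $U\ge200T$ and $t_0+U\le d$.
Suppose that the $x$th $1$ is not overtaken before time $t_0$, that it is among the first $T$ letters of $W_{t_0+T}$,
and that $V_x(t_0+T)\ge N^{3/2}$. Then
\[
V_x(t_0+U)\ge\frac{U}{128\,T}\,V_x(t_0+T).
\]
\end{lem}

\noindent{\bf Proof.} Treat the first $x$ letters $1$ as a single block. Its swaps can be delayed without
affecting the others. Let $V=V_x(t_0+T)$, and suppose that the conclusion fails. The interval $[t_0+T,t_0+U)$
contains at least $U/(64T)$ disjoint intervals of length $32T$. One of them, say $[t_*,t_*+32T)$, contains at
most $V/2$ swaps of the block.

Among the first $V$ swaps of the block, the passages form a shape $\lambda$ and the exchanges form a skew shape
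$\mu$. Both come from words of length at most $T$. We fix $\lambda,\mu,t_*$ and the parameters of the lemma, in $e^{O(N)}$ ways.

Erase these $V$ swaps. Carry out the exchanges at the right end of the block at times in $[t_0+T,t_0+9T)$, and
then the passages at times in $[t_0+9T,t_0+17T)$, in any way. Delay the swaps of the block with times in $[t_0+T,t_*)$ by $16T$.
Move those at time $t_*+\tau$, $0\le\tau<32T$, to time $t_*+16T+\lfloor\tau/2\rfloor$. By \eqref{vol},
\[
X\ge\vol(\lambda)\vol(\mu)\,(8T)^V.
\]
There are at most $\vol(\lambda)\vol(\mu)(2T)^V$ possibilities for the old times of the erased swaps. The old
columns are determined by the way in which the exchanges of gap $r$ interleave with the passages of track $r$,
for all $r$. This leaves at most $2^V$ possibilities. Undoing the rounding costs at most $2^{V/2}$. Hence
$Y/X\le2^{-V/2}$, and the lemma follows from $V\ge N^{3/2}$.\qed

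\medskip
From now on $a,b,c,d\ge\delta N$. Let $n$ be a large integer, depending only on $\delta$, and put
\begin{equation}\label{scales}
m=\lfloor2^{-3n}N\rfloor,\qquad U=\lfloor\delta N/3\rfloor,\qquad \mathcal P=\{2^im: n\le i<2n\}.
\end{equation}
Call a history \emph{regular} if both it and its reversal have the properties in Lemma~\ref{arrival} and
Lemma~\ref{rate}.

\begin{lem}\label{sparse}
There is a constant $K$, depending on $\delta$ but not on $n$, such that the following holds for large $n$.
Consider a regular history and $0\le s\le s'-\delta N$, $s'<d$. Suppose that the first $m$ letters of $W_s$
contain a $2$ or a $3$, and that the first $m$ letters of $W_{s'}$ contain a $1$ or a $2$. Then for at least $4n/5$
of the numbers $P\in\mathcal P$, the first $P$ letters of $W_{s+U}$ contain at most $4KP/n$ letters $1$, and the
first $P$ letters of $W_{s'-U}$ contain at most $4KP/n$ letters $3$.
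\end{lem}

\noindent{\bf Proof.} Let $\theta(x)$ be the time at which the $x$th $1$ is first overtaken. This function
is non-increasing, and $\theta(m)\le s$. Below, $x$ ranges over the numbers $2^im$ with $2\le i<2n$. Put
$D(x)=\theta(x/4)-\theta(2x)$, so that $\sum_xD(x)\le3N$. Let $\kappa=\gamma/3000$, and call $P\in\mathcal P$
\emph{good} if
\[
D(x)\le\kappa Ux/P\qquad\text{whenever } KP/n\le x\le P.
\]
We have
\[
\sum_{P\in\mathcal P}\ \sum_{x\ge KP/n}D(x)\frac Px\le\frac{2n}{K}\sum_xD(x)\le\frac{6Nn}{K}.
\]
So at most $6Nn/(K\kappa U)$ numbers $P$ are not good, and we choose $K$ to make this at most $n/10$. Then at least
$4n/5$ numbers $P$ are good both for the history and for its reversal. Take such a $P$.

Let $u$ and $u'$ be the numbers of $1$'s and of $3$'s which we have to bound. By reversal we may assume that $u\ge u'$.
Suppose that $u>4KP/n$, and choose $x$ with $2x\le u<4x$. Then $KP/n\le x\le P$. Put $t_0=\theta(2x)$, and let $T=gx$ be
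the least multiple of $x$ with $T\ge2D(x)+P$. As $P\le2^{-n}N$ and $n$ is large,
\[
T\le2D(x)+2P\le3\kappa Ux/P\le U/200 .
\]

The passage $(1,x/4)$ has level $x/4+D(x)/g\le3x/4$. By Lemma~\ref{arrival}, with $x$ in place of $P$, the $x$th $1$ is overtaken
more than $\gamma x$ times before time $t_0+T$. The same is then true for the $1$'s with numbers $x+1,\dots,2x$, and so
$V_{2x}(t_0+T)\ge\gamma x^2$. The $1$ with number $2x$ stays among the first $P\le T$ letters until time $s+U\ge t_0+U$.
Lemma~\ref{rate} therefore gives
\[
V_{2x}(t_0+U)\ge\frac{\gamma x^2U}{128\,T}\ge\frac{\gamma xP}{384\,\kappa}>7xP.
\]
But all these swaps concern letters which are among the first $P$ letters of $W_{s+U}$, and at most $u'<4x$ of
those are $3$'s. So there are at most $2xP$ passages and $4xP$ exchanges, a contradiction.\qed

\section{Rerouting a letter which has arrived too early}\label{reroute}

We start by inserting an additional letter into a history. Suppose that the swaps of the history lie in
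a window of at least $2pg$ consecutive times. Insert a \emph{marked} $3$ into the initial word, at a place which has at least
$\ell$ letters $2$ to its left, where $\ell\le p$. Choose $\ell$ distinct times of the window, the \emph{schedule}. We replay
the history with two additional rules.
\begin{enumerate}
\item[(a)] Suppose that the next swap concerns the two neighbours of the marked letter. If the right neighbour is a
$3$, we first transfer the mark to it. Otherwise the left neighbour is a $1$, and we first let the marked letter
overtake it. Then we perform the swap.
\item[(b)] After the other swaps of a scheduled time, the marked letter moves left until it has overtaken one $2$. On the
way it overtakes the $1$'s which it meets, and the mark is transferred across the $3$'s.
\end{enumerate}
An \emph{action} of the mark is one of four things: overtaking a $1$, overtaking a $2$, a transfer to the left, or a
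transfer to the right.

\begin{lem}\label{insert}
The given history and the schedule are determined by the resulting history, the initial place of the mark and
the list of its actions. Moreover, suppose that all $1$'s and $3$'s which can become neighbours of the mark belong to a set $E$ of
at most $p$ letters. Then there are at least $g^\ell$ schedules for which the mark performs at most $9p$ actions.
\end{lem}

\noindent{\bf Proof.} The initial place and the list tell us which letters the mark overtakes, and which of
the $3$'s carries the mark each time. Erasing the corresponding entries from the records of the $1$'s and
$2$'s gives the old records, and the places of these entries give the schedule. So the first assertion
follows from (E1).

Let $I_1,\dots,I_{2p}$ be consecutive intervals of $g$ times each, and let $B_i$ be the $i$th $2$ to be overtaken by
the mark. For $0\le\sigma<p$, count the swaps between a letter of $E$ and some $B_i$ which have their time in
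$I_{\sigma+i}\cup I_{\sigma+i+1}$. There are at most $p^2$ candidates, and each is counted for at most two values
of $\sigma$. Fix a $\sigma$ for which at most $2p$ swaps are counted, and allow any schedule whose $i$th time lies in
$I_{\sigma+i}$.

Suppose that the mark is transferred to the left across the same $3$ of the given history twice. In between, this $3$ catches up with
the mark. If $j$ scheduled moves have been made when it first does so, then it has overtaken $B_j$ after the $j$th
move and before the next one. This swap is one of those counted, and different repetitions give different
swaps. So there are at most $3p$ transfers to the left. For each $3$ the directions of the transfers alternate, so there are at most $4p$
transfers to the right. At most $2p$ letters are overtaken.\qed

\medskip
If we read words from right to left and replace $i$ by $4-i$, we obtain the same statement for a marked $1$ which
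moves to the right.

Recall the notation \eqref{scales}. Let $p$ be an integer with $2^{n-2}m\le p\le2^{-n}N$, and put $M=9Kp/n$. Denote by $A$
the first $3$, by $B$ the $p$th $2$ and by $C$ the first $1$.

\begin{lem}\label{early}
Let $n$ be large in terms of $\delta$, and let $0\le t_1<t_2<d$ with $t_2-t_1\ge\delta N/10$. The probability
that all of the following hold is at most $e^{-p}$.
\begin{enumerate}
\item[(i)] $A$ is among the first $m$ letters of $W_{t_1}$.
\item[(ii)] To the left of the $(p+1)$st $2$ there are at most $M$ letters $1$ in $W_{t_1}$, and at most $M$
letters $3$ in $W_{t_2}$.
\item[(iii)] Among the exchanges of $A$ with the $2$'s numbered $p,p-1,\dots,m$ there are at least $p/3$
consecutive ones whose dates lie in an interval of length $2N/n$.
\item[(iv)] Either $C$ is to the right of $B$ in $W_{t_1}$ \emph{(Case I)}, or $C$ is to the left of the
$(p-1)$st $2$ in $W_{t_2}$ \emph{(Case II)}.
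\end{enumerate}
\end{lem}

\noindent{\bf Outline of the proof of Lemma~\ref{early}.} We remove the exchanges in (iii) by switching the tails of
$A$ and $B$, as in the Lindstr\"om--Gessel--Viennot involution. We make up for them in the window $t_1<t\le t_2$, where each has about $N/p$
possible times, instead of about $N/(np)$. In Case II we also send a $1$ across the $2$'s in the opposite direction, and compensate
for this by a second switch in the future.

\medskip
\noindent{\bf Proof of Lemma~\ref{early} -- The details.} In this proof the implied constants may depend on
$\delta$, but not on $n$.

\medskip
\noindent{\bf Step 1: The past and the future.} From the swap at which $A$ overtakes $B$ up to and including time $t_1$, we
give $A$ the value $2$ and $B$ the value $3$. We omit this swap and all swaps which now concern equal letters. The
remaining swaps of $A$ and $B$ in this period are with $1$'s, and they are still allowed. We arrive at the word
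$W_{t_1}$ with the values of $A$ and $B$ interchanged.

In Case I we leave the history after time $t_2$ unchanged, and put $W=W_{t_2}$. In Case II we perform the reversed operation.
After time $t_2$, and until $B$ overtakes $C$, we give $B$ the value $1$ and $C$ the value $2$. We omit the swap of $B$ and $C$
and all swaps of equal letters. This is a history which starts from the word $W$ obtained from $W_{t_2}$ by
interchanging the values of $B$ and $C$.

\medskip
\noindent{\bf Step 2: The window.} In the part of the old history with times $t_1<t\le t_2$ we delete $B$, and
in Case II also $C$. We give $A$ the value $2$ and omit its swaps with $2$'s. Call the result the
\emph{background}.

We insert a marked $3$ at the place of $B$. It has $p$ letters $2$ to its left, and we let it overtake $p-m-1$ of
them. In Case II we next insert a marked $1$ at the place of $C$. We let it be overtaken by those of the first $p-1$
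letters $2$ of the background which are initially to its right. The initial word is now the one reached in Step~1.

Both marks stay to the left of the old $(p+1)$st $2$. By (ii), Lemma~\ref{insert} applies to both insertions,
with $|E|\le2M+1\le p$ and $g=\lfloor(t_2-t_1)/(2p)\rfloor$. Let $L\le2p$ be the total number of scheduled moves. We fix $L$
and the case. The number of choices is then
\begin{equation}\label{X2}
X\ge g^L\ge(N/p)^Le^{-O(p)}.
\end{equation}

It remains to reach $W$ by additional swaps at the end of time $t_2$. At this moment the marked $3$ is to the
right of the place of $A$, by (i). In Case II the marked $1$ is to the left of the old $(p-1)$st $2$, and we first move it to the right,
to the place of $B$. The $2$ at the place of $A$ has to go to the place of $B$ in Case I, and to that of $C$ in Case II.
\begin{itemize}
\item If its destination is to its right, we bring the marked $3$ immediately to the left of it, and then move the
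$2$. It meets no $1$, by (iv) in Case I, and because $C$ was the first $1$ in Case II.
\item If its destination is to its left, we move the $2$ first. It meets no $3$, because $A$ was the first $3$.
Then we bring the marked $3$ to the former place of $A$.
\end{itemize}
Moving a letter across an equal letter requires no swap. So this adjustment uses $O(M+m)$ swaps, and we have
constructed a history from $1^a2^b3^c$ to $3^c2^b1^a$.

Before the adjustment, the marks take part in $O(M)$ swaps apart from their $L$ scheduled swaps with $2$'s. All complete histories
have the same number of swaps. Hence the number $D$ of old swaps which we have omitted or deleted satisfies
\begin{equation}\label{D}
D\le L+O(M+m).
\end{equation}

\medskip
\noindent{\bf Step 3: Recovering the old history.} We specify the places of $A,B,C$ at both ends of the window, and those of
the marks before the adjustment. This can be done in $N^{O(1)}$ ways, and allows us to undo the adjustment. We specify the lists of actions
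in $e^{O(p)}$ ways. By Lemma~\ref{insert} we then know the background and the schedules.

The $D$ missing swaps fall into at most seven groups. Each group can be restored from a non-decreasing sequence in
$[0,N]$ and little else.
\begin{itemize}
\item Three groups consist of the omitted exchanges of $A$ and of $B$ in the past, and of $A$ in the background. Changing a $2$
into a $3$, or conversely, does not affect the times of the passages. The exchanges of one group lie in consecutive
gaps. By (E2) it is enough to know the first gap and the dates.
\item Two groups consist of the omitted swaps of $B$ and of $C$ in the future. They are treated in the same way after reversal.
\item Two groups consist of the swaps of the deleted letters in the window. By (E1) it is enough to know their times and the
values of the other letters involved. For the values there are $e^{O(p)}$ possibilities.
\end{itemize}
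The number of non-decreasing sequences of length $j\le N$ in $[0,N]$ is at most
\[
\frac{(2N)^j}{j!}\le\Big(\frac Np\Big)^je^{2p}.
\]
The exchanges in (iii) are omitted in Step~1, and we treat them as a group of their own. Their number $j$ satisfies
$p/3\le j\le p\le N/n$. For their dates there are only
\[
(N+1)\,\frac{(3N/n)^j}{j!}\le (N+1)\,n^{-p/3}\Big(\frac Np\Big)^je^{3p}
\]
possibilities. With \eqref{D} we obtain $Y\le N^{O(1)}e^{O(p)}(N/p)^{L+O(M+m)}n^{-p/3}$.

Now $\log(N/p)\le3n$ and $(M+m)n=O(p)$. So by \eqref{X2},
\[
Y/X\le N^{O(1)}e^{O(p)}n^{-p/3}.
\]
We sum over $L$ and the two cases. As the implied constants do not depend on $n$, the result is at most $e^{-p}$
if first $n$ and then $N$ is large enough.\qed

\section{The proofs of Theorem~\ref{th1} and Theorem~\ref{th2}}\label{proofs}

For Theorem~\ref{th2}, choose $K$ as in Lemma~\ref{sparse}, then $n$ large enough for Lemma~\ref{sparse} and
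Lemma~\ref{early}, and put $\varepsilon=2^{-3n}$. A history is regular with probability at least $1-4\exp(-N^{3/4})$.

Suppose that the conclusion of the theorem fails for a regular history and a pair $s,s'$. Either the
larger of the two offending letters is a $3$, or the smaller is a $1$. Reversal interchanges these possibilities. At the
cost of a factor $2$ we may therefore assume that the first $m$ letters of $W_s$ contain the first $3$, which we again call $A$, and that
the first $m$ letters of $W_{s'}$ contain a $1$ or a $2$.

By time $s$ the letter $A$ has overtaken all $2$'s with numbers at least $m$, in decreasing order. For
$P\in\mathcal P$ consider the difference between the dates of its exchanges with the $2$'s numbered $P/4$ and $P/2$.
These differences add up to at most $N$, so at most $n/2$ of them exceed $2N/n$. Hence there is a $P\in\mathcal P$
for which the difference is at most $2N/n$ and the conclusion of Lemma~\ref{sparse} holds. Among the first $P$ letters,
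the number of $1$'s never increases and the number of $3$'s never decreases. So both are at most $4KP/n$ in $W_t$ for all
$s+U\le t\le s'-U$.

Let $t$ be the midpoint of this interval, rounded down. If the first $1$ is to the left of the $2$ numbered $P/2-1$ in $W_t$, put
$p=P/2$ and $(t_1,t_2)=(s+U,t)$. Otherwise put $p=P/2-1$ and $(t_1,t_2)=(t,s'-U)$. For large $n$ the $(p+1)$st $2$ is
among the first $P$ letters throughout, and $4KP/n\le9Kp/n$. Thus (i)--(iv) of Lemma~\ref{early} hold, with Case II for the first
choice and Case I for the second. There are at most $N^3$ triples $(p,t_1,t_2)$. The conclusion of
Theorem~\ref{th2} therefore fails with probability at most
\[
4\exp(-N^{3/4})+2N^3e^{-m}\le\exp(-N^{2/3}).
\]
This proves Theorem~\ref{th2}.

\medskip
For Theorem~\ref{th1} we apply Theorem~\ref{th2}, with $\delta/4$ in place of $\delta$, to each of the eight sides.
Let $\varepsilon'\le\delta$ be the resulting constant, and let $m'=\lfloor\varepsilon'N\rfloor$. The total probability of
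failure is less than $e^{-\sqrt N}$.

Consider a side of length $d$. For $j=2,3$ let $\tau_j$ be the least $t$ such that the first $m'$ letters of $W_t$
contain a letter $\ge j$, and put $\tau_j=d$ if there is no such $t$. The first $m'$ letters of $W_t$ are all equal to
\[
1\ \text{ if } t<\tau_2,\qquad 2\ \text{ if } \tau_2+\delta N/4\le t<\tau_3,\qquad
3\ \text{ if } t\ge\tau_3+\delta N/4 .
\]
In each of these ranges, the initial parts of the ribbons fill a parallelogram which rests on our side and is
tiled by translates of one rhombus. The first and the third parallelogram, if present, also have a side on a neighbouring
side of the octagon. We choose the two points of our side at distances $\tau_2$ and $\tau_3$ from the corner next to $W_0$.

Now take a rhombus at distance at most $\varepsilon N$ from our side and at least $\delta N$ from these two points. If $\varepsilon$ is small, the
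nearest point of the side lies on the base of one of the three parallelograms. Its distance from the ends of
this base is at least $\delta N/2$, except for an end at which the parallelogram fills a corner of the octagon. Hence the
rhombus lies in this parallelogram, provided that $\varepsilon$ is small enough in terms of $\delta$, $\varepsilon'$
and the angles of the octagon. It is therefore frozen, and Theorem~\ref{th1} is proved.

\end{document}
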